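\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\K}{{\mathbb K}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\eps}{\varepsilon}

\title{Finitely Presented Simple Algebras of Polynomial Growth\\ over Arbitrary Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
To an algebra $B$ over a field $\K$ and an integer $b\geq 2$, a $\Z^2$-graded algebra $\cA(B;b)$ is associated by means of an aperiodic set of tiles. It is proven that $\cA(B;b)$ is finitely presented and central simple whenever $B$ is, and its growth is estimated. In particular, infinite-dimensional finitely presented simple algebras of polynomial growth exist over every field, finite fields included. Over every field, each rational number not smaller than~$4$, and a set of irrational numbers dense in $[4,\infty)$, is realized as the Gelfand--Kirillov dimension of such an algebra. Finitely presented simple algebras of quasi-polynomial intermediate growth, and a finitely presented infinite-dimensional simple Lie algebra of polynomial growth, are also constructed over every field.

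\medskip
\noindent\emph{2020 Mathematics Subject Classification:} 16P90; 16S15; 16D30; 17B65; 37B51
\end{abstract}

\section{Introduction}

This paper is concerned with the following question: \emph{is there an infinite-dimensional, finitely presented, simple algebra of polynomial growth over a finite field?} In characteristic zero the Weyl algebra has all these properties. So does a quantum torus, as soon as the ground field contains a non-zero element that is not a root of unity. Both are generalized Weyl algebras~\cite{Bav}, and both owe their simplicity to a scalar of infinite additive or multiplicative order. Over a finite field there is no such scalar, and they become finite modules over their centres. Group algebras do not help, since finitely generated groups of polynomial growth are virtually nilpotent~\cite{Gro}. The question thus asks whether finitely many relations over a finite field can allow only polynomial growth and yet have no solutions in matrices, to the extent that the algebra they define has no proper non-zero quotients at all.

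Examples are known if one of the conditions is dropped. The Leavitt algebras $L(1,n)$ are finitely presented and simple over any field~\cite{Lea}, but they grow exponentially. Nekrashevych~\cite{Nek} used minimal subshifts over $\Z$ to construct finitely generated simple algebras of polynomial growth over any field, and Greenfeld~\cite{Gre} obtained many types of intermediate growth in a similar way. The algebra of an infinite minimal subshift over $\Z$ is never finitely presented, because any finite set of its relations is also satisfied by a periodic sequence. Finitely presented semigroups of non-integer Gelfand--Kirillov dimension were constructed by Belov and Ivanov~\cite{BelIva}, and finitely presented algebras of growth $\exp\big(n^{d/(d+1)}\big)$ by Ko\c{c}ak~\cite{Koc}. In characteristic zero, simple algebras of intermediate growth also arise as central quotients of enveloping algebras of affine Kac--Moody algebras~\cite{BisSie}. Over a finite field, we know of no earlier infinite-dimensional finitely presented simple algebra of subexponential growth.

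We answer the question in the affirmative. We begin by describing a finite set of tiles built from digits in base $b$, and use it to attach an algebra $\cA(B;b)$ to any algebra $B$. The algebra $\cA(B;b)$ is finitely presented if $B$ is. Its relations do not say that the idempotents which describe tiles at different sites commute. The main step, Theorem~\ref{thm.faithful}, shows that they commute nevertheless, and identifies $\cA(B;b)$ with a crossed product of an explicit algebra of functions by~$\Z^2$. From this we deduce in Theorem~\ref{thm.simple} that $\cA(B;b)$ is central simple if $B$ is, and estimate its growth in Theorem~\ref{thm.growth}. If $B$ is the algebra of $m\times m$ matrices, the Gelfand--Kirillov dimension of $\cA(B;b)$ is $4+2\log_b m$. Iterating the construction gives finitely presented simple algebras of intermediate growth, in which the logarithm of the growth function is comparable to a power of $\log n$; see Corollary~\ref{cor.main}. Finally, in Theorem~\ref{thm.Lie} we answer the same question for Lie algebras.

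The tiles are a variation on the hierarchical tilings of Robinson~\cite{Rob}; see also~\cite{Moz}. Aperiodic tilings were used to build finite presentations by Ivanov-Pogodaev and Kanel-Belov in their work on nil semigroups~\cite{IvaBel}. The idea that finitely many orbits of relations can force infinitely many elements to commute goes back to Baumslag~\cite{Bau}. Once Theorem~\ref{thm.faithful} is available, the arguments for simplicity and growth follow the usual pattern for crossed products, as in~\cite{Nek}.

All algebras, other than Lie algebras, are associative, unital and non-zero, and their homomorphisms preserve the unit. The ground field $\K$ is arbitrary.

\section{Preliminaries}

Fix an integer $b\geq 2$, not necessarily prime, and let $\Z_b=\varprojlim \Z/b^n\Z$. The \emph{level} $v(x)$ of $x\in\Z_b$ is the largest $k$ such that $b^k$ divides $x$, with $v(0)=\infty$. For $h\in\Z/b^3\Z$, let $\nu(h)$ be the largest $k\leq 3$ such that $b^k$ divides $h$. If $x=\sum_{j\geq0}x_jb^j$ is the expansion of $x$ into digits and $x_{-1}=0$, we write
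\[
[x]_k:=x_{k-1}+bx_k+b^2x_{k+1}\in\Z/b^3\Z,\qquad k\geq 0.
\]
Thus $[x]_k$ depends only on $x$ modulo $b^{k+2}$, and
\begin{equation}\label{digits}
[x]_0=bx,\qquad [bx]_{k+1}=[x]_k,\qquad \big[x+b^{k+1}j\big]_k=[x]_k+b^2j,\qquad j\in\Z.
\end{equation}
Furthermore, for $k\geq1$,
\begin{equation}\label{carry}
[x]_k-[x-1]_k=\begin{cases}1,&\mbox{if } v(x)\geq k-1,\\ 0,&\mbox{otherwise}.\end{cases}
\end{equation}

\begin{Definition}\label{def.tile}
Let $\Omega=(\Z_b\setminus\Z)^2$. The \emph{tile} of $\xi=(x,y)\in\Omega$ is the tuple $\tau(\xi)=(\pi,\delta,h_1,l_1,h_2,l_2)$, where
\begin{equation}\label{tile}
\begin{gathered}
\pi=(\pi_1,\pi_2)=\xi \bmod b^2,\qquad \delta=\max\{-2,\min\{2,v(y)-v(x)\}\},\\
h_1=[x]_{v(y)},\qquad l_1=[y]_{v(y)},\qquad h_2=[y]_{v(x)},\qquad l_2=[x]_{v(x)}.
\end{gathered}
\end{equation}
The finite set of all tiles is denoted by $T$. The \emph{increments} of a tile are
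\[
d_1=\begin{cases} b,& b\nmid\pi_2,\\ 1,& b\mid \pi_2,\ \delta\leq 1,\\ 0,&\delta=2,\end{cases}
\qquad
d_2=\begin{cases} b,& b\nmid\pi_1,\\ 1,& b\mid \pi_1,\ \delta\geq -1,\\ 0,&\delta=-2.\end{cases}
\]
\end{Definition}

Elements of $\Z^2$ are called \emph{sites}, and rows and columns of sites are called \emph{lines}. We write $\eps_1=(1,0)$ and $\eps_2=(0,1)$. Once a point $\xi\in\Z_b^2$ is chosen, the site $g$ is given the coordinates $(x,y)=\xi+g$. Its row then has \emph{level} $v(y)$, and its column has level $v(x)$. One may think of $h_1$ as a counter that runs along a row and of $l_1$ as a label of that row.

Everything is symmetric under the exchange of the two coordinates, which swaps the indices $1$, $2$ and changes the sign of $\delta$. We usually state only the version for rows.

\begin{Lemma}\label{lem.tile}
The tiles have the following properties.
\begin{enumerate}\itemsep=0pt
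\item[$(1)$] For all $\xi\in\Omega$,
\[
\pi(\xi-\eps_1)=\pi(\xi)-\eps_1,\qquad l_1(\xi-\eps_1)=l_1(\xi),\qquad h_1(\xi-\eps_1)=h_1(\xi)-d_1(\xi).
\]
\item[$(2)$] If $b\nmid\pi_2$, then $h_1=b\pi_1$, $l_1=b\pi_2$ and $\delta\leq0$.
\item[$(3)$] If $\delta\leq1$, then $\delta=1-\nu(h_1)$.
\item[$(4)$] If $\delta=0$, then $h_1=l_2$.
\item[$(5)$] Every tile has $\nu(l_1)=1$. The tiles $\tau(\xi)$ and $\tau(b\xi)$ can differ only in the entry $\pi$.
\item[$(6)$] A tile is determined by $\pi$, $h_1$, $h_1-d_1$, $l_1$, $h_2$ and $l_2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Statements (1), (2), (4) and (5) follow from \eqref{digits}--\eqref{tile}. If $\delta\leq1$ and $k=v(y)$, then $v(x)\geq k-1$. Hence $\nu([x]_k)=\min\{3,v(x)-k+1\}$, which gives (3). Finally, $\delta=2$ if $d_1=0$, and otherwise $\delta$ is given by (3). This proves (6).
\end{proof}

By a \emph{variable} in an algebra, with values in a finite set $X$, we mean a family $F=(F_i)_{i\in X}$ of orthogonal idempotents with sum $1$. For a map $\varphi\colon X\to Y$, the variable $\varphi(F)$ consists of the idempotents $\sum_{\varphi(i)=j}F_i$, $j\in Y$. Two variables are equal if they are equal as families. We say that $F$ \emph{takes values in} $X'\subseteq X$ if $F_i=0$ for all $i\notin X'$. We say that $F$ is \emph{scalar} if it takes only one value, and then we identify $F$ with that value.

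\begin{Definition}\label{def.alg}
Let $B$ be an algebra. The algebra $\cC(B;b)$ is generated by variables $\tau(g)=(e_t(g))_{t\in T}$ and by the images of algebra maps $r_1^g$, $r_2^g$ defined on $B$, for all $g\in\Z^2$. For a function $f$ on $T$, write $f(g)$ for the variable $f(\tau(g))$. The defining relations are, for all $g\in\Z^2$, $t\in T$, $a,a'\in B$ and $i=1,2$,
\begin{subequations}\label{rel}
\begin{gather}
\pi(g-\eps_i)=\pi(g)-\eps_i,\qquad l_i(g-\eps_i)=l_i(g),\qquad h_i(g-\eps_i)=(h_i-d_i)(g),\label{rel.match}\\
r_i^{g-\eps_i}=r_i^g,\qquad \big[e_t(g),r_i^g(a)\big]=0,\label{rel.wire}\\
e_t(g)\big(r_1^g(a)-r_2^g(a)\big)=0\quad\mbox{if }\delta(t)=0,\qquad
e_t(g)\big[r_1^g(a),r_2^g(a')\big]=0\quad\mbox{if }\delta(t)\neq0.\label{rel.cross}
\end{gather}
\end{subequations}
The group $\Z^2$ acts on $\cC(B;b)$ by translating sites, and we set
\[
\cA(B;b):=\cC(B;b)\rtimes\Z^2=\bigoplus_{g\in\Z^2}\cC(B;b)\,u_g .
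\]
\end{Definition}

\begin{Lemma}\label{lem.fp}
If $B$ is finitely presented, then so is $\cA(B;b)$.
\end{Lemma}

\begin{proof}
The generators at the site $g$ are the conjugates by $u_g$ of those at the site $0$. Hence $\cA(B;b)$ is generated by the commuting units $u_{\eps_1}$, $u_{\eps_2}$ and their inverses, the variable $\tau(0)$ and two copies of $B$, subject to the relations \eqref{rel} with $g=0$. It suffices to impose these for $a$, $a'$ in a finite generating set of~$B$.
\end{proof}

\section{A faithful representation of $\cC(B;b)$}

In this section we realize $\cC(B;b)$ as an algebra of functions on $\Omega$. Let $\cM$ be the union of the algebras $\cM_k=B^{\otimes(k+1)}$ under the inclusions $z\mapsto z\otimes1$. Let $\iota_k\colon B\to\cM$, $k\geq0$, be the inclusions of the tensor factors. The group $\Z^2$ acts on the algebra $\operatorname{Fun}(\Omega,\cM)$ of all functions $\Omega\to\cM$ by $(g\cdot f)(\xi)=f(\xi+g)$.

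\begin{Theorem}\label{thm.faithful}
There is an injective $\Z^2$-equivariant algebra map $\Theta\colon\cC(B;b)\to\operatorname{Fun}(\Omega,\cM)$ such that $\Theta(e_t(g))$ is the indicator function of $\{\xi\mid\tau(\xi+g)=t\}$ and
\[
\Theta\big(r_1^g(a)\big)(\xi)=\iota_{v(y)}(a),\qquad \Theta\big(r_2^g(a)\big)(\xi)=\iota_{v(x)}(a),\qquad\mbox{where }(x,y)=\xi+g.
\]
\end{Theorem}

\begin{proof}
These functions satisfy \eqref{rel.match} by Lemma~\ref{lem.tile}(1), and they satisfy \eqref{rel.wire} and \eqref{rel.cross} by inspection. So $\Theta$ exists, and it is clearly equivariant.

Suppose that $z\neq0$ and $\Theta(z)=0$. Choose an ideal $J$ maximal among those that do not contain~$z$, and let $\cQ=\cC(B;b)/J$. Every non-zero ideal of $\cQ$ contains the image of $z$. Hence $\cQ$ has no central idempotents other than $0$ and $1$, and \emph{every central variable in $\cQ$ is scalar}. We work in $\cQ$, and show that the image of $z$ is zero.

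\emph{Step $1$. Lines of level zero.} For $\xi\in\Z_b^2$ and $k\geq0$, consider the following statement, in which coordinates and levels are taken with respect to $\xi$.
\begin{quote}
$P_k(\xi)$: the variable $\pi$ at every site, the variables $\delta$, $h_1$, $l_1$ on every row of level at most~$k$, and the variables $\delta$, $h_2$, $l_2$ on every column of level at most $k$ are scalar and are given by~\eqref{tile}.
\end{quote}
This statement depends only on $\xi$ modulo $b^{k+2}$. By \eqref{rel.match}, $\pi(0)=\pi(g)-g$ for all $g$. Therefore $\pi(0)$ commutes with the generators at every site, and so it is scalar. Let $\xi$ be any lift of its value. Then $P_0(\xi)$ holds by Lemma~\ref{lem.tile}(2),~(3).

\emph{Step $2$. Lines of finite level.} Let $k\geq1$ and assume $P_{k-1}(\xi)$. We show that $P_k\big(\xi+b^{k+1}j\big)$ holds for some $j=(j_1,j_2)\in\Z^2$.

Consider a row of level $k$. Apply the assumption to the columns that cross it. This gives $\delta=2$ and $d_1=0$ at the sites with $v(x)\leq k-2$, and it gives $\delta=1$ and $d_1=1$ at the sites with $v(x)=k-1$. Let $H$ be the variable $h_1$ at a site of the row with $b^k\mid x$. By \eqref{rel.match},
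\[
h_1=H+i\qquad\mbox{at } x+ib^{k-1},\qquad i=1,\dots,b-1.
\]
By Lemma~\ref{lem.tile}(3), none of these variables takes a value divisible by $b$. Hence all values of $H$ are divisible by $b$.

The same conclusion applies to $h_1$ at $x+b^k$, where we also have $h_1-d_1=H+b-1$. Both $h_1$ and $h_1-d_1$ are functions of the tile at this site, so $d_1=1$ there. By Lemma~\ref{lem.tile}(3), $\delta$ takes only non-positive values there. This holds at every site of the row with $v(x)\geq k$. In view of \eqref{carry}, $d_1=[x]_k-[x-1]_k$ along the whole row. Consequently, the variable
\[
s:=h_1-[x]_k
\]
is the same at all sites of the row. Its values are divisible by $b$.

By symmetry, $\delta$ takes only non-negative values at the sites with $v(y)\geq k$ of a column of level~$k$. Therefore $\delta=0$ wherever a row and a column of level $k$ cross, and $\nu(h_1)=1$ at such crossings. As the crossing moves along the row, $[x]_k$ runs through $b,2b,\dots,(b-1)b$ modulo $b^2$. It follows that all values of $s$ are divisible by $b^2$.

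By Lemma~\ref{lem.tile}(4), $s=l_2-[x]_k$ at each of these crossings, and $l_2$ does not change along a column. Thus $s$ is the same variable for all rows of level $k$. It is a function of the tile at each site of each row or column of level $k$, and so it commutes with all generators at such sites.

We claim that $s$ is central. Let $g$ be any site. The variable $\pi(g)$ is scalar. The variable $l_1$ and the map $r_1$ do not change along the row of $g$, and this row crosses a column of level $k$. Hence $s$ commutes with $l_1(g)$ and with $r_1^g(B)$.

Next consider $h_1(g)$. If the row of $g$ has level less than $k$, then $h_1(g)$ is scalar. Otherwise, $d_1$ is scalar at all sites of this row with $v(x)<k$, by $P_{k-1}(\xi)$. Let $g'$ and $g''=g'+b^k\eps_1$ be the consecutive sites of the row with $v(x)\geq k$ such that $g$ is $g'$ or lies strictly between them. By~\eqref{rel.match}, $h_1(g)$ differs by a constant both from $h_1(g')$ and from $(h_1-d_1)(g'')$. At least one of $g'$, $g''$ lies in a column of level exactly $k$. Hence $s$ commutes with $h_1(g)$. As $g$ is arbitrary, $s$ also commutes with $(h_1-d_1)(g)=h_1(g-\eps_1)$.

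In the same way, using the rows of level $k$, one finds that $s$ commutes with $l_2(g)$, $r_2^g(B)$ and $h_2(g)$. By Lemma~\ref{lem.tile}(6), $s$ commutes with $\tau(g)$, and the claim follows.

Therefore $s$ is scalar, say $s=b^2j_1$. Symmetrically, $h_2-[y]_k=b^2j_2$ on all columns of level~$k$. Replace $\xi$ by $\xi+b^{k+1}j$. This changes neither $P_{k-1}$ nor the set of lines of level $k$. By \eqref{digits} and Lemma~\ref{lem.tile}(4), the counters and labels of these lines are now given by \eqref{tile}. So is $\delta$, by Lemma~\ref{lem.tile}(3). This proves $P_k$.

Passing to the limit, we obtain $\xi\in\Z_b^2$ such that $P_k(\xi)$ holds for all $k$. By \eqref{rel.wire} and \eqref{rel.cross}, all rows and columns of a given finite level $k$ carry the same algebra map $\rho_k\colon B\to\cQ$.

\emph{Step $3$. Lines of infinite level.} At most one row and at most one column have infinite level. We call them \emph{exceptional}. After translating $z$ and $J$, we may assume that every exceptional line passes through the site $0$.

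On an exceptional row, $\delta=2$ at all sites other than $0$. Hence $l_1=l_1(0)$ along this row, while $h_1=h_1(0)$ to the right of $0$ and $h_1=(h_1-d_1)(0)$ to the left of $0$. The same applies to an exceptional column. In particular, every $\tau(g)$ is a function of $\tau(0)$.

Evaluate the six functions in Lemma~\ref{lem.tile}(6) at the site $0$. Each resulting variable is either scalar or a function of the tile at every site of one half of an exceptional line. Such a half-line crosses lines of every finite level. Therefore $\tau(0)$ commutes with all $\rho_k(B)$. By \eqref{rel.wire}, it also commutes with $r_1^0(B)$ and $r_2^0(B)$. Thus $\tau(0)$ is central, and all the variables $\tau(g)$ are scalar.

Divide the lines into classes as follows. The lines of each finite level form a class. If there are two exceptional lines and $\delta(0)=0$, they form one class. Otherwise each exceptional line is a class on its own. By \eqref{rel.cross}, lines in the same class carry the same map $B\to\cQ$. Maps belonging to different classes have commuting images, since one can choose a row in one of the two classes and a column in the other, and $\delta\neq0$ where they cross.

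\emph{Step $4$. Comparison with a point of $\Omega$.} Let $S$ be a square centred at $0$ that contains all sites occurring in an expression for $z$. Choose $N\geq2$ that exceeds by at least two the finite levels of all lines meeting $S$. We define $\eta\in\Omega$, with $\eta\equiv\xi$ modulo $b^N$, as follows.
\begin{itemize}\itemsep=0pt
\item If there is no exceptional line, let $\eta=\xi$.
\item If there are two, then $\xi=0$. The value of $\tau(0)$ belongs to $T$, so it equals $\tau(\omega)$ for some $\omega\in\Omega$. Let $\eta=b^N\omega$.
\item If only the row is exceptional, then $\xi=(x,0)$. Choose $x',y'\in\Z_b\setminus\Z$ such that $x'\equiv x$ modulo~$b^N$, $[x']_{N+1}=h_1(0)$, and $y'\equiv l_1(0)$ modulo $b^3$. Let $\eta=\big(x',b^Ny'\big)$. The case of a single exceptional column is symmetric.
\end{itemize}
The entry $\pi$ and the entries that belong to lines of finite level agree on $S$ with those defined by~$\eta$, by the choice of $N$. The remaining entries agree at the site $0$, by Lemma~\ref{lem.tile}(5) and \eqref{digits}. They then agree on all of $S$, by \eqref{rel.match} and Lemma~\ref{lem.tile}(1). Thus $\tau(g)=\tau(\eta+g)$ for all $g\in S$. Moreover, two lines meeting $S$ lie in the same class if and only if they have the same level with respect to~$\eta$.

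Let $n$ be the number of classes that meet $S$. In the expression for $z$, replace each $e_t(g)$ by its value $0$ or $1$. Replace each $r_i^g(a)$ by $a$, placed in the factor of $B^{\otimes n}$ indexed by the class of the corresponding line. This gives an element $z_0\in B^{\otimes n}$. The value $\Theta(z)(\eta)$ is the image of $z_0$ under an injective map $B^{\otimes n}\to\cM$, so $z_0=0$. On the other hand, by Step~3, the image of $z$ in $\cQ$ is the image of $z_0$ under an algebra map $B^{\otimes n}\to\cQ$. Hence $z\in J$, which is a contradiction.
\end{proof}

From now on we identify $\cC(B;b)$ with its image under $\Theta$. All lines have finite level with respect to a point of $\Omega$. Hence the elements of $\cC(B;b)$ are locally constant in the $b$-adic topology of $\Omega$.

\section{Simplicity and growth of $\cA(B;b)$}

In this section we show that $\cA(B;b)$ inherits central simplicity from $B$, and we compare the growth of the two algebras. By a \emph{congruence class} modulo $b^k$ we mean the intersection of $\Omega$ with a coset of $b^k\Z_b^2$. The group $\Z^2$ permutes these classes transitively. The indicator function of $U\subseteq\Omega$ is denoted by $1_U$.

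\begin{Lemma}\label{lem.cylinder}
Let $k\geq0$, let $\chi_k$ be the indicator function of the zero class modulo $b^{k+2}$, and set
\[
w=u_{\eps_2},\qquad r=r_1^0,\qquad f_0=\sum_{\pi(t)=0}e_t(0),\qquad f=\sum_{h_1(t)=0,\ l_1(t)=b}e_t(0).
\]
Then, for all $a_0,\dots,a_k\in B$,
\begin{equation}\label{word}
\chi_k\,\iota_0(a_0)\cdots\iota_k(a_k)=f_0\,w\,r(a_0)\,w^{-1}\prod_{j=1}^k w^{b^j}f\,r(a_j)\,w^{-b^j}.
\end{equation}
In particular, $\cC(B;b)$ contains $1_U\cM_k$ for every congruence class $U$ modulo $b^{k+2}$.
\end{Lemma}

\begin{proof}
Clearly $f_0=\chi_0$. Let $j\geq0$ and suppose that $b^{j+1}$ divides $\xi=(x,y)$. Then $v\big(y+b^j\big)=j$, so the value of $r(a_j)$ at $\xi+b^j\eps_2$ is $\iota_j(a_j)$. The value of $f$ at this point is $1$ if and only if $[x]_j=0$ and $\big[y+b^j\big]_j=b$, that is, if and only if $b^{j+2}$ divides $\xi$. Formula \eqref{word} follows by induction on $k$. The last assertion follows by translation.
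\end{proof}

\begin{Theorem}\label{thm.simple}
If $B$ is simple with centre $\K$, then so is $\cA(B;b)$.
\end{Theorem}

\begin{proof}
Tensor products of central simple algebras are central simple, so each $\cM_k$ is central simple.

A non-zero ideal $I$ of $\cA(B;b)$ contains an element $z=\sum_gc_gu_g$ with $c_0\neq0$. Choose $\xi\in\Omega$ such that $a=c_0(\xi)\neq0$, and let $U$ be the class of $\xi$ modulo $b^{k+2}$. For large $k$, we have $a\in\cM_k$, the function $c_0$ is constant on $U$, and $U\cap(U+g)=\varnothing$ for all $g\neq0$ with $c_g\neq0$. Then $1_Uz1_U=1_Ua\in I$. By Lemma~\ref{lem.cylinder} and the simplicity of $\cM_k$, we get $1_U\in I$. The sum of the distinct translates of $1_U$ is $1$, hence $I=\cA(B;b)$.

A central element commutes with all $1_U$, so it is a function $c\in\cC(B;b)$. It commutes with all $1_U\cM_k$, so its values lie in $\K$. It is invariant under $\Z^2$ and constant on some congruence class, so it is constant.
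\end{proof}

\begin{Lemma}\label{lem.patch}
Let $k\geq1$, let $S\subset\Z^2$ be a rectangle and let $g\in S$. Suppose that, with respect to $\xi\in\Omega$, every line of level at least $k$ that meets $S$ passes through $g$. Then the class of $\xi$ modulo $b^{k+1}$ and the tile $\tau(\xi+g)$ determine all tiles $\tau(\xi+g')$, $g'\in S$. They also determine which lines meeting $S$ have equal levels.
\end{Lemma}

\begin{proof}
The class of $\xi$ determines $\pi$, the levels that are smaller than $k$, and the counters, labels and values of $\delta$ on the lines of these levels. In particular, it determines the increments at all sites of $S$ other than $g$. The entries on the remaining lines are recovered from $\tau(\xi+g)$ by Lemma~\ref{lem.tile}(1). If there are two remaining lines, they have equal levels if and only if $\delta(\xi+g)=0$.
\end{proof}

Let $B$ be generated by a finite-dimensional subspace $W$ containing $1$, and write $\gamma_B(n)=\dim W^n$. Then $\cA=\cA(B;b)$ is generated by the span $V$ of the elements $u_{\eps_i}^{\pm1}$, $e_t(0)$ and of the spaces $r_i^0(W)$. We write $\gamma_\cA(n)=\dim V^n$. The Gelfand--Kirillov dimension of $\cA$ is $\limsup_n\log\gamma_\cA(n)/\log n$; see~\cite{KraLen}.

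\begin{Theorem}\label{thm.growth}
There is a constant $c>1$ such that, for all large $n$,
\[
c^{-1}n^4\,\gamma_B\!\left(\left\lfloor\frac{n}{c\log n}\right\rfloor\right)^{\log_bn-c}\leq\gamma_\cA(n)\leq c\,n^4\,\gamma_B(n)^{\log_bn+4}.
\]
\end{Theorem}

\begin{proof}
Let $S=[-n,n]^2\cap\Z^2$. Let $C_n$ be the span of all products of at most $n$ elements $e_t(g)$, $r_i^g(a)$ with $g\in S$ and $a\in W$. Then $V^n\subseteq\sum_{g\in S}C_nu_g$.

Let $k$ be the least integer such that $b^k>2n$, so that $b^k\leq2bn$ and $k\leq\log_bn+2$. For every $\xi\in\Omega$, at most one row and one column meeting $S$ have level at least $k$. Define the \emph{type} of $\xi$ to be the family of tiles $\tau(\xi+g)$, $g\in S$, together with the partition of the lines meeting $S$ according to their levels. By Lemma~\ref{lem.patch}, there are at most $|T|b^{2k+2}\leq4|T|b^4n^2$ types.

Evaluations at points of the same type differ on $C_n$ by a permutation of the tensor factors of~$\cM$, so they have the same kernel. The lines meeting $S$ have at most $k+2$ distinct levels, so each evaluation has rank at most $\gamma_B(n)^{k+2}$ on $C_n$. By Theorem~\ref{thm.faithful},
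\[
\gamma_\cA(n)\leq(2n+1)^2\cdot4|T|b^4n^2\cdot\gamma_B(n)^{k+2},
\]
which gives the upper bound.

For the lower bound, let $k$ now be the largest integer such that $10b^{k+2}\leq n$, and let $\ell=\lfloor n/(2k+2)\rfloor-1$. Consider the elements
\[
u_g\,\chi_k\,\iota_0(a_0)\cdots\iota_k(a_k)\,u_{g'}^{-1},\qquad g,g'\in\big\{0,\dots,b^{k+2}-1\big\}^2,
\]
where each $a_j$ runs through a basis of $W^\ell$. They are linearly independent, because the $u_g\chi_ku_{g'}^{-1}$ form a system of matrix units. After cancelling adjacent powers of $w$ in \eqref{word}, one sees that they lie in $V^m$, where
\[
m=4b^{k+2}+2b^k+(k+1)(\ell+1)\leq n.
\]
Hence $\gamma_\cA(n)\geq b^{4k+8}\gamma_B(\ell)^{k+1}$. Since $k$ differs from $\log_bn$ by a bounded amount, this gives the lower bound.
\end{proof}

\begin{Corollary}\label{cor.main}
Let $\K$ be any field.
\begin{enumerate}\itemsep=0pt
\item[$(1)$] For all $m\geq1$ and $b\geq2$, the algebra $\cA(M_m(\K);b)$ is finitely presented and central simple. Its growth function lies between two positive multiples of $n^{4+2\log_bm}$.
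\item[$(2)$] The Gelfand--Kirillov dimensions of finitely presented central simple $\K$-algebras include all rational numbers in $[4,\infty)$, and a set of irrational numbers that is dense in $[4,\infty)$.
\item[$(3)$] For every integer $s\geq1$, there is a finitely presented central simple $\K$-algebra such that the logarithm of its growth function lies between two positive multiples of $(\log n)^s$, for large $n$. For $s\geq2$, this algebra has intermediate growth.
\end{enumerate}
\end{Corollary}

\begin{proof}
(1) Apply Lemma~\ref{lem.fp} and Theorems~\ref{thm.simple} and~\ref{thm.growth} with $W=B=M_m(\K)$. In this case $\gamma_B(n)=m^2$ for all $n\geq1$.

(2) Taking $m=2^i$ and $b=2^j$ in (1) gives the numbers $4+2i/j$. Taking $m=3^i$ and $b=2^j$, with $i\geq1$, gives the irrational numbers $4+(2i/j)\log_23$.

(3) For $s=1$ take $\cA(\K;2)$. If $B$ has the required properties for $s$, then $\cA(B;2)$ has them for $s+1$, by the same three results.
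\end{proof}

\begin{Remark}
If $\K$ is finite, then $\cA=\cA(\K;b)$ is an infinite simple ring that is finitely presented as a ring. In contrast to the Leavitt algebras, it is stably finite. Indeed, suppose that $\cA^m\cong\cA^m\oplus P$ with $P\neq0$. Then every finite power of $P$ is a summand of $\cA^m$, and $P$ is a generator because $\cA$ is simple. Hence $\cA^{m+1}$ embeds in $\cA^m$. If the matrix of the embedding has entries in $V^d$, then $(m+1)\gamma_\cA(n)\leq m\gamma_\cA(n+d)$ for all $n$, which contradicts polynomial growth.
\end{Remark}

\section{A simple Lie algebra associated to $\cA(\K;b)$}

In this section we write $\cA=\cA(\K;b)$ and $\cC=\cC(\K;b)$. By Theorem~\ref{thm.faithful}, $\cC$ is a commutative algebra of $\K$-valued functions generated by idempotents. In order to pass to Lie algebras we need to control the first Hochschild homology of $\cA$.

\begin{Lemma}\label{lem.HH}
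The space $HH_1(\cA)$ is finite-dimensional.
\end{Lemma}

\begin{proof}
Since $\cA$ is strongly $\Z^2$-graded with degree-zero part $\cC$, there is a spectral sequence~\cite{Lor}
\[
H_i\big(\Z^2,H_j(\cC,\cA)\big)\Longrightarrow HH_{i+j}(\cA).
\]
The algebra $\cC$ is a directed union of finite products of copies of $\K$, so $H_j(\cC,\cA)=0$ for $j>0$. Let $g\neq0$ and $c\in\cC$. If $b^k$ does not divide $g$, then $1_Ucu_g=[1_U,1_Ucu_g]$ for every congruence class $U$ modulo $b^k$. Summing over $U$ shows that $cu_g\in[\cC,\cA]$. Hence $H_0(\cC,\cA)=\cC$, and $HH_1(\cA)\cong H_1\big(\Z^2,\cC\big)$.

For $k\geq0$, let $N_k$ be the $\K\big[\Z^2\big]$-module generated by the indicator functions of the sets
\[
\big\{b^k\omega\mid\omega\in\Omega,\ \tau(\omega)=t\big\},\qquad t\in T.
\]
These functions lie in $\cC$ by Lemmas~\ref{lem.tile}(5) and~\ref{lem.cylinder}. They are supported in the zero class modulo~$b^k$. Therefore $N_k$ is induced from the $b^k\Z^2$-module that they generate, and rescaling by $b^k$ identifies the latter with the $\Z^2$-module $N_0$. By Shapiro's lemma, $H_1\big(\Z^2,N_k\big)\cong H_1\big(\Z^2,N_0\big)$. This space is finite-dimensional, since $N_0$ is a finitely generated module over the Noetherian ring $\K\big[\Z^2\big]$.

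We claim that every $c\in\cC$ lies in $N_k$ for all large $k$. Suppose that $c$ depends only on the tiles in $[-n,n]^2$, where $n\geq1$. Let $b^k>2n$, and let $U$ be a congruence class modulo $b^k$. Choose $g$ such that $U+g$ is the zero class and both coordinates of $g$ have the least possible absolute value. Then Lemma~\ref{lem.patch} applies to all $\xi\in U$ and to the smallest rectangle containing $[-n,n]^2$ and $g$. Writing $\xi+g=b^k\omega$, we see that $\tau(\omega)$ determines both $\xi$ modulo $b^{k+2}$ and $\tau(\xi+g)$. Hence it determines $c(\xi)$. Thus $1_Uc\in N_k$ for every $U$, which proves the claim.

Since each $N_k$ is finitely generated, $\cC$ is the directed union of the $N_k$. Homology commutes with directed unions, so $\dim H_1\big(\Z^2,\cC\big)\leq\dim H_1\big(\Z^2,N_0\big)$.
\end{proof}

\begin{Theorem}\label{thm.Lie}
Let $\K$ be any field. Let $L$ be the quotient of $\mathfrak{sl}_5(\cA)=[M_5(\cA),M_5(\cA)]$ by its intersection with $\K\cdot1$. Then $L$ is an infinite-dimensional, finitely presented, simple Lie algebra of polynomial growth.
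\end{Theorem}

\begin{proof}
By a theorem of Herstein~\cite{Her}, if $R$ is a noncommutative simple ring with centre $Z$, then $[R,R]/([R,R]\cap Z)$ is a simple Lie ring, unless $R$ has characteristic $2$ and dimension $4$ over $Z$. By Theorem~\ref{thm.simple}, this applies to $R=M_5(\cA)$ with $Z=\K$. So $L$ is simple. It is infinite-dimensional because it contains a copy of $\cA$ in each off-diagonal position.

Zelmanov and Zhang~\cite{ZelZha} proved that the universal central extension of $\mathfrak{sl}_n(R)$, $n\geq3$, is finitely presented if the algebra $R$ is. Kassel and Loday~\cite{KasLod} proved that, for $n\geq5$, the kernel of this extension is the cyclic homology group $HC_1(R)$. The latter is a quotient of $HH_1(R)$. By Lemmas~\ref{lem.fp} and~\ref{lem.HH}, $L$ is therefore a quotient of a finitely presented Lie algebra by a finite-dimensional ideal. Hence $L$ is finitely presented.

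Finally, a finite generating set of $\mathfrak{sl}_5(\cA)$ consists of matrices with entries in some $V^d$. Brackets of length at most $n$ then have entries in $V^{dn}$. By Corollary~\ref{cor.main}(1), they span a space of dimension $O\big(n^4\big)$.
\end{proof}

\section{Outlook}

The algebras $\cA(B;b)$ contain arbitrarily large families of non-zero orthogonal idempotents, so they are neither domains nor Noetherian. These idempotents record a position in the plane, and the construction depends on them. We do not know whether there is an infinite-dimensional finitely presented simple algebra over a finite field that is Noetherian, or that is a domain of polynomial growth.

The smallest Gelfand--Kirillov dimension obtained here is $4$. One factor $n^2$ in the growth comes from the group $\Z^2$, and the other from the number of patterns in a square of side $n$. Whether a finitely presented simple algebra over a finite field can have dimension in $[2,4)$, and in particular whether it can have quadratic growth like the Weyl algebra, is not settled by our method.

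There are only countably many finitely presented algebras over a finite field, so most real numbers do not occur as their dimensions. Hierarchical tilings are able to carry out computations~\cite{Rob}. One could try to use this to select the levels that carry a copy of $B$, and so to describe all the dimensions that occur. This would require control of both simplicity and the number of patterns in the presence of a computation.

\end{document}
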